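\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def \R {\mathbb{R}}
\def \C {\mathbb{C}}
\def \A {\mathbb{A}}
\def \E {\mathbb{E}}
\def \P {\mathbb{P}}
\def \GG {\mathcal{G}}
\def \UU {\mathcal{U}}
\def \XX {\mathcal{X}}
\def \e {\varepsilon}
\def \d {\delta}
\def \l {\lambda}
\def \La {\Lambda}
\newcommand{\tn}[1]{\| #1 \|_{\mathbb{T}}}
\newcommand{\av}[1]{[\![ #1 ]\!]}

\begin{document}
\title[]{The Littlewood-Offord problem and smoothness of random hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the singularity problem for random forms of a fixed degree $d \ge 3$
in many variables. A form in $n$ variables with independent $\pm 1$
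coefficients defines a smooth complex hypersurface, except with probability
exponentially small in $n$. For cubics, the singularity probability is
$(5/16+o(1))^n$. For every degree $m \ge 2$, we also find the exact exponential
rate of the probability that $n$ independent sign forms have a common nontrivial
zero. The proofs rest on a Littlewood-Offord estimate for the gradient
of a random form, which remains valid on superexponentially small scales.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Smoothness of random hypersurfaces}

A {\em random sign form} of degree $d$ in $n$ variables is the polynomial
$$
f(z) = \sum_{|\alpha| = d} \xi_\alpha z^\alpha, \qquad z \in \C^n,
$$
where $\xi_\alpha$ are independent uniform signs. We call $f$ {\em singular}
if $\nabla f(z) = 0$ for some $z \ne 0$. Otherwise $f$ defines a smooth
projective hypersurface. How likely is $f$ to be singular? A companion problem
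asks how likely $n$ independent sign forms are to have a common zero
$z \ne 0$, that is, to have zero resultant.

In the lowest degrees these are classical problems on random matrices.
The resultant of linear forms is the determinant of a sign matrix.
Koml\'os \cite{K} showed that it vanishes with probability $o(1)$, and
Kahn, Koml\'os and Szemer\'edi \cite{KKS} gave an exponential bound.
Rudelson and Vershynin \cite{RV} obtained such a bound for all subgaussian
matrices, along with the correct order of the smallest singular value.
For signs, Tikhomirov \cite{T} found the rate $(1/2+o(1))^n$, and
Hu, Song and Wu \cite{HSW} recently found the asymptotics.

For quadratic forms one arrives at random symmetric matrices. Costello, Tao
and Vu \cite{CTV} proved that symmetric Bernoulli matrices are usually
invertible. An exponential bound is due to Campos, Jenssen, Michelen and
Sahasrabudhe \cite{CJMS}, and the sharp rate appears in the preprint \cite{O}.

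For nonlinear equations, the known results fix the number of variables and
let the degree grow. Kozma and Zeitouni \cite{KZ} studied common roots in that
regime. Browning and Sawin conjectured that a random sign form is then
nonsingular with probability tending to one. Ono and Swaminathan \cite{OS}
proved their conjecture, with the bound $O_n(d^{-1/2})$ on the singularity
probability. In many variables there are estimates for condition numbers of
random systems \cite{N, EPR}, but these concern real zeros.

To our knowledge, for no fixed $d \ge 3$ was the singularity probability known
to tend to zero as $n \to \infty$. We show that it is exponentially small,
and for cubics we determine the rate.

\begin{theorem}[Smoothness: cubics]  \label{t: cubic}
A random sign form of degree $3$ in $n$ variables is singular with
probability $(5/16+o(1))^n$.
\end{theorem}

The number $5/16$ is the largest probability with which a random quadratic
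sign form vanishes at a given nonzero point. In general, put
$$
q_m := \sup \big\{ \P(g(z) = 0) :\ k \ge 1, \ z \in \C^k \setminus \{0\} \big\},
$$
where $g$ is a random sign form of degree $m$ in $k$ variables. We shall see
that for $m \ge 2$
\begin{equation}  \label{q}
q_2 = \frac{5}{16}, \qquad
0 < q_m \le 2^{-m-1} \binom{m+1}{\lfloor (m+1)/2 \rfloor} \le \frac38,
\end{equation}
and that $q_m$ equals the binomial expression when $m$ is odd.

\begin{theorem}[Smoothness: any degree]  \label{t: smooth}
Fix $d \ge 3$. A random sign form of degree $d$ in $n$ variables is singular
with probability at most $(q_{d-1}+o(1))^n$.
\end{theorem}

\begin{theorem}[Resultants]  \label{t: resultant}
Fix $m \ge 2$. Then $n$ independent random sign forms of degree $m$ in $n$
variables have a common zero in $\C^n \setminus \{0\}$ with probability
$(q_m+o(1))^n$.
\end{theorem}

\noindent {\bf Remarks.}
1. Theorem~\ref{t: resultant} extends Tikhomirov's theorem, in which
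$q_1 = 1/2$, to all degrees. We do not claim that the rate in
Theorem~\ref{t: smooth} is sharp for $d \ge 4$.

2. The upper bounds also hold for approximate zeros, up to the accuracy
$\exp(-3n\sqrt{\log n})$. Moreover, zeros that are not close to sparse vectors
occur with superexponentially small probability. See Theorem~\ref{t: main}
and Proposition~\ref{p: incompressible}.

\subsection{The Littlewood-Offord problem}

For a fixed point $x$, the vector $\nabla f(x)$ is a sum of the vectors
$\nabla x^\alpha$ with random signs. Bounding the probability that it falls in
a small ball is a Littlewood-Offord problem in dimension $n$.

We take our main idea from Rudelson and Vershynin \cite{RV}. A random sum
behaves as if it had a bounded density, down to a scale set by the arithmetic
of its coefficients. They measure this scale by the {\em essential least common
denominator} (LCD), the first dilation that brings the coefficients close to
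nonzero integers. Vectors with a given LCD have unusually small nets on the
corresponding scale. A union bound over each level set therefore shows that
they are not solutions of the random system.

In \cite{RV}, the remaining vectors are handled by exposing one last row, in
which the determinant is linear. We have no such step, because the discriminant
of $f$ has exponentially large degree. We use instead that there are $n$
equations on a space of dimension $n-1$. A union bound on scale $\e$ gains from
this a single factor $\e$, while it loses at least $C^n$. So we need
\begin{equation}  \label{intro sbp}
\P \big( \|\nabla f(x)\|_2 \le \e n^{d/2} \big) \le (\e \log^C n)^n
\qquad \text{for } \e \ge e^{-n \sqrt{\log n}},
\end{equation}
with all $n$ powers of $\e$, although the partial derivatives are dependent.
Theorems~\ref{t: generic} and \ref{t: sbp} give \eqref{intro sbp} for well
spread real points of norm about $\sqrt n$, outside a set of
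superexponentially small measure. They also give a version for complex points.
No such estimate can hold for sign matrices, where a row contains only $n$
random bits.

\subsection{Outline of the argument}

The characteristic function of $\nabla f(x)$ is large at a frequency $y$ only
if the symmetrization of $y \otimes x \otimes \cdots \otimes x$ is close to an
integer tensor. In Section~\ref{s: lcd} we show that for most $x$ there are
very few such $y$. As in Tikhomirov's inversion of randomness \cite{T}, we
choose $x$ at random. The vector $y$ is essentially determined by about
$\sqrt n$ of its coordinates. We borrow this use of a fingerprint from
Campos, Mattos, Morris and Morrison \cite{CMMM}. Given the fingerprint, the
unexposed coordinates of $x$ must fall in a set with large gaps, like the
recurrence set of \cite{RV}. For tensors of order two this argument reaches
only about the scale $e^{\sqrt n}$. The new point is that its conclusion
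produces much wider gaps for tensors of order three, and a second application
goes beyond $e^{Cn}$.

Section~\ref{s: sbp} deduces the small ball estimate. In Section~\ref{s: main}
we split the sphere as in \cite{RV}. The compressible vectors give the main
term. The others are sorted into level sets by their distance to the set of
generic points, and this distance plays the part of the reciprocal of the LCD.

\section{Preliminaries}

We fix $m \ge 2$ and $d = m+1$. Constants $C, c > 0$ depend only on $m$ and may
change from line to line, and $n$ is large. Put
$$
L = \log n, \qquad R = \exp(n L^{1/2}), \qquad Q = \exp(n^{1/2} L^{3/4}).
$$
We write $\|x\|_* = n^{-1/2}\|x\|_2$, and $\tn{t}$ for the distance from
$t \in \R$ to the integers. For a set $T$ of indices,
$x^T = \prod_{i \in T} x_i$.

We treat two models of a random map $F = (F_1,\ldots,F_n)$ together. In the
{\em independent model}, the $F_i$ are independent sign forms of degree $m$.
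In the {\em gradient model}, $F = \nabla f$ for a sign form $f$ of degree $d$.
In both, $\bar F = n^{-m/2} F$.

\subsection{Real and complex points}

A complex point can be arbitrarily close to a real one, and then its two real
equations live on different scales. This difficulty is familiar from
\cite{RV2}. We remove it by rescaling the imaginary part.

Throughout, $\A$ is either $\R$ or one of the algebras
$$
\A_\d = \{ p + q\iota :\ p,q \in \R \}, \qquad \iota^2 = -\d^2,
\qquad 0 \le \d \le 1.
$$
Its real dimension is $r \in \{1,2\}$, and its {\em basis} is $\{1\}$ or
$\{1,\iota\}$. All estimates are uniform in $\d$. For $a = p+q\iota$ put
$$
|a|^2 = p^2+q^2, \qquad N(a) = p^2+\d^2q^2, \qquad \ell(a) = q.
$$
For $\A = \R$ put $N(a) = a^2$ and $\ell(a) = a$. Then $|ab| \le 2|a||b|$, and
$|a^{-1}| = |a|/N(a)$ when $N(a) \ne 0$. Every real linear functional on $\A$
has the form $a \mapsto \ell(sa)$, and its norm is $|s|$.
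The letter $\La$ always denotes a real linear map $\A \to \A$.
Since $F$ has real coefficients, it acts on $\A^n$.

\subsection{The Lipschitz constant}

\begin{lemma}[Lipschitz bound]  \label{l: lip}
There is an event $\UU$ of probability at least $1-e^{-cL^2n}$ on which
$$
\|\bar F(x) - \bar F(x')\|_* \le CL \|x-x'\|_*
$$
for all $x,x'$ in $\C^n$, or in any $\A^n$, with $\|x\|_*, \|x'\|_* \le 2$.
Moreover, on $\UU$, replacing $\A_\d$ by $\A_{\d'}$ changes $\bar F(x)$ by at most
$CL|\d-\d'|$ in this norm.
\end{lemma}

\begin{proof}
Write $F(z) = T(z,\ldots,z)$, where the $m$-linear map $T$ carries the
coefficient of each monomial at its nondecreasing tuple of indices. Each sign
occurs in at most $d$ entries of $T$, with weight at most $d$. For fixed real
unit vectors, Hoeffding's inequality gives
$$
\P \big( |\langle w, T(z^1,\ldots,z^m) \rangle| > L\sqrt n \big) \le 2e^{-cL^2n}.
$$
A union bound over $(1/2d)$-nets of the $d$ spheres shows that
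$\|T\| \le 2L\sqrt n$ with the required probability. Both claims follow by
expanding multilinearly into real components.
\end{proof}

\subsection{Atoms of a random form}

We use Erd\H{o}s's inequality \cite{E}: if real numbers $a_1,\ldots,a_M$ satisfy
$|a_j| > t \ge 0$, then for every $b \in \R$
\begin{equation}  \label{erdos}
\P \Big( \Big| \sum_j \xi_j a_j - b \Big| \le t \Big)
\le 2^{-M} \binom{M}{\lfloor M/2 \rfloor}.
\end{equation}
The right side is nonincreasing in $M$ and is $O(M^{-1/2})$. For $t=0$ the
inequality also holds for complex numbers, by projection onto a suitable line.

\begin{lemma}[Atoms]  \label{l: atoms}
The supremum defining $q_m$ is attained, and \eqref{q} holds. Moreover, for
every $\eta > 0$ there is $t > 0$ such that $\P(|g(z)| \le t) \le q_m + \eta$
for all $k$ and all unit vectors $z \in \C^k$.
\end{lemma}

\begin{proof}
If $z$ has one nonzero coordinate then $g(z) \ne 0$. If it has $j \ge 2$, then
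\eqref{erdos} applies with $M = \binom{j+m-1}{m} \ge m+1$. This gives the upper
bound in \eqref{q}, attained at $z = (1,1)$ for odd $m$. A zero of any fixed
binary sign form shows that $q_m > 0$. Thus only bounded $j$ matter, and the
supremum is over finitely many values. For $m=2$, the four polynomials
$1 \pm t \pm t^2$ are pairwise coprime, so $j=2$ gives at most $1/4$.
For $j \ge 3$ we have $M \ge 6$, which gives at most $5/16$, with equality
at $(1,1,1)$.

Suppose the last claim fails along a sequence of unit vectors $z$, with
$t \to 0$. Arrange the coordinates in decreasing order of modulus, and fix a
large integer $K$. We may assume that $\sum_{i>K} |z_i|^2$ has a limit $\sigma$
and that the first $K$ coordinates have a limit $z^0$. If $\sigma = 0$, then
$z^0$ is a unit vector and $g(z) \to g(z^0)$ in $L_2$. Hence
$\limsup \P(|g(z)| \le t) \le q_m$, a contradiction.

Let $\sigma > 0$. Split the indices into residue classes modulo $K$. Each class
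eventually has $\sum |z_i|^2 \ge \sigma/2K$. Let $Y_j$ be the part of $g(z)$
formed by the monomials in the $j$-th class. The $Y_j$ are independent and
symmetric, $\E|Y_j|^2 \ge (\sigma/2K)^m/m!$, and
$\E|Y_j|^4 \le 3(\E|Y_j|^2)^2$. By the Paley-Zygmund inequality,
$\P(|Y_j| > 2t) \ge 3/16$ for small $t$. So, with probability $1-O(1/K)$, at
least $K/20$ of their real parts, or of their imaginary parts, exceed $t$ in
modulus. Condition on each $Y_j$ up to sign and on the rest of $g$. Then
\eqref{erdos} gives $\P(|g(z)| \le t) = O(K^{-1/2})$ with an absolute constant.
This is less than $q_m$ for large $K$, again a contradiction.
\end{proof}

\section{Essential LCD of a random point}  \label{s: lcd}

For $x,y \in \A^n$, $s \in \A$ and $J \subseteq \{1,\ldots,n\}$, define
$$
\psi_J(s) = \sum_{T \subseteq J, \, |T| = m} \tn{\ell(s x^T)}^2,
\qquad
\Psi(y) = \sum_{|S| = d}
 \Big\| \sum_{i \in S} \ell(y_i x^{S \setminus \{i\}}) \Big\|_{\mathbb{T}}^2 .
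$$
Let $\La_0(p+q\iota) = p - mq\iota$ if $r=2$, and $\La_0 = 0$ if $r=1$.
When $\d = 0$, the function $\Psi$ vanishes on the real multiples of
$(\La_0 x_i)_i$, so we have to allow this one direction.

\begin{definition}[Generic points]
A set $J$ is an {\em anchor} of $x$ if $|J| \le 3n/L$ and
$$
\psi_J(s) \ge n^{1.9} \min(|s|,1)^2 \qquad \text{for all } |s| \le 2R.
$$
The point $x$ is {\em generic} if, whenever $\max_i |y_i| \le R$ and
$\Psi(y) \le n^{2.01}$, there are an anchor $J$ and an integer $\l$ with
$|\l| \le nR^{r-1}$ such that
\begin{equation}  \label{generic}
|y_i - \l \La_0 x_i| \le n^d \qquad \text{for all } i \in J.
\end{equation}
The set of generic points is denoted by $\GG$.
\end{definition}

Taking $y=0$ shows that every generic point has an anchor.

\begin{theorem}[Most points are generic]  \label{t: generic}
The set $\{ x \in \A^n \setminus \GG : \|x\|_* \le 2 \}$ has Lebesgue measure
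at most $\exp(-cnL^{3/4})$.
\end{theorem}

Fix a set $H$ of $\lceil n/2 \rceil$ indices. In this section the points
$x_i$, $i \in H$, are independent and uniform in
$$
\Omega = \{ a \in \A :\ |a| \le L, \ N(a) \ge \exp(-L^{3/4}) \}.
$$
Multiplication by an element of $\Omega$ changes norms by a factor
$n^{\pm o(1)}$. We call an event {\em typical} if it fails with probability at
most $n^{-cn}$. An intersection of $C^n$ such events, with a common $c$, is
typical. For a finite family in $\A$ write
$$
\av{a_i}_{i \in I} = \frac{1}{|I|} \sum_{i \in I} \tn{\ell(a_i)}.
$$
This quantity satisfies the triangle inequality. Averages over several indices
include the tuples with repetitions.

\subsection{Vectors and products of vectors}

\begin{lemma}[Sets with gaps]  \label{l: gaps}
Let $E \subseteq \Omega$ be measurable, let $e$ be a basis element, and let
$h_0, h_1 > 0$. Suppose that $a, a+he \in E$ with $h \in [-h_0,h_0]$ implies
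$|h| \le h_1$. Then
$$
\P(x_i \in E) \le CL^2 h_1/\min(h_0,1).
$$
\end{lemma}

\begin{proof}
On a line parallel to $e$, the set $\Omega$ is covered by $3L/\min(h_0,1)$
intervals of length $h_0$. Each meets $E$ in a set of diameter at most $h_1$.
Apply Fubini's theorem, noting that $\Omega$ has measure at least $1$.
\end{proof}

Call a set $B \subseteq H$ {\em good} if
$$
\av{s x_i}_{i \in B} \ge n^{-0.01} \min(|s|,1)
\qquad \text{for all } |s| \le n^{|B|/1000}.
$$
Call a pair of disjoint sets $B,B' \subseteq H$ {\em good} if
$$
\av{s x_i x_j}_{i \in B, j \in B'} \ge n^{-0.03} \min(|s|,1)
\qquad \text{for all } |s| \le R^2.
$$
These are lower bounds on the essential LCD of $(x_i)$ and of $(x_ix_j)$.

\begin{lemma}[Good sets and pairs]  \label{l: good}
Let $B,B' \subseteq H$ be disjoint sets of size $k \ge \sqrt n$. The pair $B,B'$
is good with probability at least $1-n^{-ck}$. The same holds for any single
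set $B \subseteq H$ of size $k \ge \sqrt n$.
\end{lemma}

\begin{proof}
Put $D = n^{k/1000}$. For $|s| \le 1/2L$ the average $\av{sx_i}_{i \in B}$ is
homogeneous in $s$. So if $B$ is not good, then $\av{sx_i} \le 2n^{-0.01}$ for
some $s$ in a fixed $(1/n)$-net of $\{1/2L \le |s| \le D\}$. The net has at most
$C(nD)^2$ points. For this $s$, at least half of the $i \in B$ satisfy
$\tn{\ell(sx_i)} \le 4n^{-0.01}$. Each does so with probability at most
$n^{-0.01+o(1)}$, by Lemma~\ref{l: gaps} with a basis element such that
$|\ell(se)| \ge |s|/2$. The union bound gives
$C(nD)^2 2^k n^{-k/200+o(k)} \le n^{-ck}$.

Now condition on a good $B$. If the pair is not good, then in the same way
there is $s$ in a maximal $(1/n)$-separated subset of
$\{1/4L^2 \le |s| \le R^2\}$ such that at least half of the $x_j$, $j \in B'$,
lie in
$$
E_s = \{ a \in \Omega :\ \av{s a x_i}_{i \in B} \le 4n^{-0.03} \}.
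$$
Since $B$ is good, Lemma~\ref{l: gaps} applies to $E_s$ with $e=1$,
$h_0 = D/|s|$ and $h_1 = 8n^{-0.02}/|s|$. Thus
$\P(x_j \in E_s) \le n^{-0.01}/\min(D, 1+|s|)$. The sum over $s$ is at most
$$
2^k n^{-k/200} \cdot Cn^2 \big( 1 + R^4 D^{-k/2} \big) \le n^{-ck},
$$
because $D^{k/2} \ge n^{n/2000} \ge R^4$.
\end{proof}

In particular, typically
\begin{equation}  \label{all good}
\text{every $I \subseteq H$ with $|I| \ge n/1000$ is good.}
\end{equation}
For such $I$ the range of $s$ includes $|s| \le R^{10}$. By homogeneity,
every real linear functional $\phi$ on $\A$ then satisfies
\begin{equation}  \label{norming}
\|\phi\| \le n^{0.01} \max_{i \in I} |\phi(x_i)|.
\end{equation}

\subsection{Tensors of order two}

For $S \subseteq H$ and $y \in \A^S$, let $\rho_S(y)$ be the infimum of the
numbers $\rho$ for which some $\La$ satisfies $|y_i - \La x_i| \le \rho$ for
at least half of the $i \in S$. Note that
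\begin{equation}  \label{rho}
\rho_S(hy + sx) = |h| \, \rho_S(y) \qquad \text{for } h \in \R, \ s \in \A.
\end{equation}
From now on $k = \lceil \sqrt n \, \rceil$, and a {\em block} is a set of size $k$.

\begin{proposition}[Order two]  \label{p: two}
Typically, the following holds for every $S \subseteq H$ with $|S| \ge n/30$
and every $y \in \A^S$ with $\max |y_i| \le R^2$. If
$$
\av{y_ix_j + x_iy_j}_{i,j \in S} \le n^{-0.3}
\quad \text{and} \quad \rho_S(y) \le Q,
$$
then $\rho_S(y) \le n^{-0.18}$.
\end{proposition}

\begin{proof}
Write $w_{ij} = \tn{\ell(y_ix_j+x_iy_j)}$ and $\theta = n^{-0.29}$. Fix disjoint
sets $A,I,K \subseteq H$ of a common size $M \ge n/200$ divisible by $k$.
We first show that the following is typical.

\smallskip
{\em Claim. Suppose that $|y_i| \le R^2$ on $A \cup I \cup K$, and that
$|y_i - \La x_i| \le 3Q$ on $A \cup I$ for an integer matrix $\La$ of norm at
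most $R^3$. Suppose that the averages of $w$ over $A \times I$ and over
$I \times K$ are at most $\theta$. Then $|y_i - \La' x_i| \le 3n^{-0.2}$
for some $\La'$ and all $i$ in a set $I' \subseteq I$ with $|I'| \ge M/2$.}
\smallskip

{\em Step 1: fingerprints.}
Partition $A$ into blocks. By Lemma~\ref{l: good} and independence, typically
at least half of them are good. Condition on $(x_i)_{i \in A \cup I}$ such that
this holds and \eqref{all good} holds for the subsets of $I$.

Given $y$, choose a good block $B$ such that $w$ has average at most $2\theta$
on $B \times I$. By Markov's inequality there is $I' \subseteq I$ with
$|I'| \ge M/2$ such that for every $i \in I'$
\begin{equation}  \label{rows}
\frac1k \sum_{j \in B} w_{ij} \le 8\theta,
\qquad \frac1M \sum_{j \in K} w_{ij} \le 4\theta.
\end{equation}
The {\em fingerprint} of $y$ consists of $B$, $I'$, $\La$, and the values
$(y_j)_{j \in B}$ rounded to the grid of step $1/n$. The number of fingerprints is
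at most $n 2^n R^{13} (CnQ)^{2k} = n^{o(n)}$.

For each fingerprint choose, if possible, a vector $\tilde y \in \A^{B \cup I'}$
that has these rounded values and satisfies the two coordinate bounds of the
Claim and the first inequality in \eqref{rows}. This choice does not involve
$(x_j)_{j \in K}$. If $y$ has this fingerprint and $i \in I'$, then
$|y_i - \tilde y_i| \le 6Q \le n^{k/1000}$ and
$\av{(y_i - \tilde y_i)x_j}_{j \in B} \le 17\theta$. Since $B$ is good,
$|y_i - \tilde y_i| \le 17n^{-0.28}$. Therefore
\begin{equation}  \label{fresh}
\av{x_j \tilde y_i + y_j x_i}_{j \in K} \le \theta_1 := n^{-0.27}
\qquad \text{for all } i \in I'.
\end{equation}

{\em Step 2: gaps.}
Fix a fingerprint and a basis element $e$, and put
$$
\rho = \min_{s \in \A} \ \max_{i \in I'} |\ell(e \tilde y_i) - \ell(s x_i)|.
$$
By \eqref{norming} the minimum is attained at some $s_0$ with $|s_0| \le R^3$.
By Helly's theorem, its value does not change if $I'$ is replaced by a suitable
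subset $W$ of at most three elements. Assume that $\rho \ge n^{-0.2}$.
Let $E$ be the set of $a \in \Omega$ for which some $|s| \le R^2$ satisfies
$$
\av{a \tilde y_i + s x_i}_{i \in I'}
 + \sum_{i \in W} \tn{\ell(a \tilde y_i + s x_i)} \le 8\theta_1.
$$
If some $y$ has our fingerprint, then by \eqref{fresh} at least half of the
$x_j$, $j \in K$, lie in $E$.

Let $a, a+he \in E$ and $|h|\rho \le n^{-0.1}$. Subtracting, we find
$|s| \le 2R^2$ such that the numbers $g_i = \ell(he\tilde y_i + sx_i)$ satisfy
$\tn{g_i} \le 16\theta_1$, both on average over $I'$ and for each $i \in W$.
Also $|g_i - \ell((hs_0+s)x_i)| \le n^{-0.1}$ on $I'$. As $I'$ is good, it follows
that $|hs_0+s| \le 2n^{-0.09}$. Hence $|g_i| < 1/2$ on $I'$, and so
$|g_i| \le 16\theta_1$ on $W$. By the choice of $W$, this means
$|h|\rho \le 16\theta_1$. Lemma~\ref{l: gaps} now gives
$$
\P(x_j \in E) \le CL^2 \theta_1 \max(n^{0.1}, 1/\rho) \le n^{-0.06}.
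$$
So our fingerprint occurs with probability at most $2^M n^{-0.03M}$. By the union
bound, typically every fingerprint that occurs has $\rho < n^{-0.2}$ for each
$e$. The numbers $\ell(e\tilde y_i)$ are the real coordinates of $\tilde y_i$,
so the Claim follows.

{\em Step 3: extension to $S$.}
Assume \eqref{all good}, and the Claim for all $A,I,K$. Let $S$ and $y$ be as in
the proposition. On at least half of $S$ we have $|y_i - \La x_i| \le 2Q$. By
\eqref{norming} we can round $\La$ to an integer matrix of norm at most $R^3$,
with $3Q$ in place of $2Q$. Choose $A,I,K$ in this half. The Claim gives $I'$
and $\La'$, and $\|\La'\| \le R^3$ by \eqref{norming}.

Define $\La''$ by $\ell(a \cdot \La' b) = \ell(\La'' a \cdot b)$. For at least
half of the $i \in S$, the average of $w_{ij}$ over $j \in I'$ is at most
$Cn^{-0.3}$. For these $i$,
$$
\av{(y_i + \La'' x_i) x_j}_{j \in I'} \le n^{-0.2+o(1)}.
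$$
Since $I'$ is good, $|y_i + \La'' x_i| \le n^{-0.18}$.
\end{proof}

\subsection{Tensors of order three}

Proposition~\ref{p: two} forbids a very long range of values of $\rho_S$.
We use this range as a gap, and so remove the assumption $\rho_S(y) \le Q$.

\begin{proposition}[Order three]  \label{p: three}
Typically, the following holds for every $y \in \A^H$ with
$\max |y_i| \le R^{3/2}$. If
$$
\av{y_ix_jx_l + x_iy_jx_l + x_ix_jy_l}_{i,j,l \in H} \le n^{-0.45},
$$
then $|y_i - \La x_i| \le n^{-0.17}$ for some $\La$ and at least $n/60$
indices $i \in H$.
\end{proposition}

\begin{proof}
Fix disjoint sets $A,A',I,K \subseteq H$ of a common size $M \ge n/10$ divisible
by $k$. Partition $A$ and $A'$ into blocks. The pairs of blocks, one from $A$ and
one from $A'$, split into $M/k$ perfect matchings, and the pairs in a matching
are independent. So by Lemma~\ref{l: good}, typically at least half of all pairs
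are good. Condition on $(x_i)_{i \in A \cup A' \cup I}$ such that this holds and
the conclusion of Proposition~\ref{p: two} holds for all $S \subseteq I$.

Let $w_{ijl}$ denote the terms of the average in the hypothesis. By Markov's
inequality there are a good pair $B,B'$ and a set $S \subseteq I$ with
$|S| \ge M/2$ such that
\begin{equation}  \label{slices}
k^{-2} \sum_{j \in B, \, l \in B'} w_{ijl} \le Cn^{-0.45}
\qquad \text{for all } i \in S.
\end{equation}
The fingerprint of $y$ now consists of $B$, $B'$, $S$, and the values of $y$ on
$B \cup B'$ rounded to the grid of step $1/n$. The number of fingerprints is at
most
\begin{equation}  \label{count}
R^{Ck} \le \exp(Cn^{3/2}L^{1/2}).
\end{equation}
For each of them choose, if possible, a vector $\tilde y$ on $B \cup B' \cup S$
that is bounded by $R^{3/2}$, has these rounded values and satisfies
\eqref{slices}. Again the choice does not involve $(x_l)_{l \in K}$. If $y$ has
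this fingerprint, then subtraction in \eqref{slices} and the goodness of the pair
give $|y_i - \tilde y_i| \le Cn^{-0.42}$ on $S$. It follows that at least half of
the $x_l$, $l \in K$, lie in the set $E$ of those $a \in \Omega$ for which some
$|s| \le R^{3/2}$ satisfies
\begin{equation}  \label{E}
\av{a(\tilde y_ix_j + x_i\tilde y_j) + sx_ix_j}_{i,j \in S} \le n^{-0.4}.
\end{equation}
The left side is the average in Proposition~\ref{p: two}, taken for the vector
$a\tilde y + \frac12 sx$.

Assume that $\rho := \rho_S(\tilde y) \ge Q^{1/2}$. Let $a, a+h \in E$, where
$h$ is real and $|h|\rho \le Q$. Apply Proposition~\ref{p: two} to the difference
of the two corresponding vectors. By \eqref{rho} we get $|h|\rho \le 1$. So
Lemma~\ref{l: gaps} gives $\P(x_l \in E) \le CL^2Q^{-1/2}$, and our fingerprint
occurs with probability at most
$$
2^M (CL^2Q^{-1/2})^{M/2} \le \exp(-cn^{3/2}L^{3/4}).
$$
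In view of \eqref{count}, typically every fingerprint that occurs has
$\rho_S(\tilde y) < Q^{1/2}$.

For such a fingerprint take any $a$ and $s$ satisfying \eqref{E}. Then
$\rho_S(a\tilde y + \frac12 sx) \le 2LQ^{1/2} \le Q$, and Proposition~\ref{p: two}
improves this bound to $n^{-0.18}$. Multiplying by $a^{-1}$ and returning to $y$,
we obtain $\rho_S(y) \le n^{-0.18+o(1)}$. Since $|S| \ge n/20$, the proposition
follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t: generic}}

First, typically every $S \subseteq H$ with $|S| \ge n/60$ contains an anchor.
Indeed, choose in $S$ a set $U$ of $m-2$ indices and $\lfloor L/200 \rfloor$
pairs of sets of size $\lceil n/L \rceil$, all disjoint. By Lemma~\ref{l: good},
typically one of these pairs $B,B'$ is good. For $J = B \cup B' \cup U$ and
$|s| \le 2R$, the Cauchy-Schwarz inequality then gives
$$
\psi_J(s) \ge (n/L)^2 \, \av{s x^U x_ix_j}_{i \in B, j \in B'}^2
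\ge n^{1.9} \min(|s|,1)^2.
$$

Assume this property, \eqref{all good}, and the conclusion of
Proposition~\ref{p: three}. We show that $x$ is generic, whatever its coordinates
outside $H$ are. Let $\max |y_i| \le R$ and $\Psi(y) \le n^{2.01}$. As $d \ge 3$,
the Cauchy-Schwarz inequality yields
\begin{equation}  \label{order d}
\av{y_{i_1}x_{i_2} \cdots x_{i_d} + \cdots
   + x_{i_1} \cdots x_{i_{d-1}}y_{i_d}}_{i_1,\ldots,i_d \in H} \le n^{-0.49}.
\end{equation}
Fix $i_4,\ldots,i_d$ so that the average over $i_1,i_2,i_3$ obeys the same bound.
This is the average in Proposition~\ref{p: three} for the vector
$py + \frac13 p'x$, where $p = x_{i_4} \cdots x_{i_d}$ and
$p' = p \sum_{j \ge 4} y_{i_j} x_{i_j}^{-1}$. Apply that proposition and divide by
$p$. We get $S \subseteq H$ with $|S| \ge n/60$ and $\La$ such that
$|y_i - \La x_i| \le n^{-0.16}$ on $S$. By \eqref{norming}, $\|\La\| \le R^2$.

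Consider the real $d$-linear form
$$
\Gamma(a_1,\ldots,a_d) = \sum_{j=1}^d \ell \Big( \La a_j \cdot \prod_{i \ne j} a_i \Big).
$$
By \eqref{order d}, the average of $\tn{\Gamma(x_{i_1},\ldots,x_{i_d})}$ over
$S^d$ is at most $n^{-0.15}$. Since $S$ is good, the functional
$\Gamma(\cdot, x_{i_2},\ldots,x_{i_d})$ has norm at most $1$ for all but a
fraction $o(1)$ of the tuples in $S^{d-1}$. For all but a fraction $o(1)$ of
$(i_3,\ldots,i_d)$, this holds for at least half of the $i_2 \in S$, so
\eqref{norming} applies in the second variable. Continuing through the variables,
we see that $|\Gamma| \le n^{d/100}$ on all tuples of basis elements.

If $r=1$, this says that $\|\La\| \le n^{d/100}$, and we take $\l = 0$. If $r=2$,
we compute
\begin{align*}
\Gamma(1,\ldots,1) &= d \, \ell(\La 1), \\
\Gamma(\iota,1,\ldots,1) &= \ell(\La\iota) + m \, \ell(\iota \La 1), \\
\Gamma(\iota,\iota,1,\ldots,1) &= 2\ell(\iota\La\iota) - (m-1)\d^2 \ell(\La 1).
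\end{align*}
The four values of $\ell$ that appear here are the entries of $\La$. Hence
$\|\La - \l\La_0\| \le Cn^{d/100}$, where $\l$ is an integer nearest to
$\ell(\iota\La 1)$. In both cases \eqref{generic} holds on $S$, and so on an
anchor in $S$. For $r=2$, the bounds $|y_i| \le R$ and
$|\La_0x_i| \ge n^{-o(1)}$ give $|\l| \le nR$. Thus $x$ is generic.

It remains to pass to Lebesgue measure. On the ball $\|x\|_* \le 2$ it is at most
$C^n$ times the standard Gaussian measure. By what we have proved, the
non-generic points with at least $n/2$ coordinates in $\Omega$ have Gaussian
measure at most $2^n (2L)^{2n} n^{-cn}$. A point of the ball has at most $4n/L^2$
coordinates of norm above $L$. So if fewer than $n/2$ of its coordinates are in
$\Omega$, then at least $n/3$ satisfy $N(x_i) < \exp(-L^{3/4})$. Such points have
Gaussian measure at most $2^n \exp(-nL^{3/4}/6)$. \qed

\section{Small ball probability}  \label{s: sbp}

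\begin{definition}[Spread points]
A point $x \in \A^n$ is {\em spread} if $\|x\|_* \le 2$, if
$\sum_i \ell(sx_i)^2 \ge n|s|^2/2$ for all $s \in \A$, and if at least $n/L^3$
coordinates satisfy $|x_i| \le L^2$ and $N(x_i) \ge L^{-5}$.
\end{definition}

\begin{theorem}[Small Ball Probability]  \label{t: sbp}
Let $x \in \A^n$ be spread. Then, in both models,
$$
\P \big( \|\bar F(x)\|_* \le \e \big) \le R^{r-1} (L^C \e)^{rn}
$$
for all $\e \ge n^{-1/3}$. If $x$ is also generic, this holds for all
$\e \ge 1/R$.
\end{theorem}

\subsection{One equation}

\begin{lemma}[Small frequencies]  \label{l: small}
If $x$ is spread, there is a set $J_1$ with $|J_1| \le 2n/L$ such that
$\psi_{J_1}(s) \ge L^{-C} n^m |s|^2$ for all $|s| \le n^{-0.6}$.
\end{lemma}

\begin{proof}
Regard the $x_i$ as vectors in $\R^r$, and let $J'$ be a uniformly random set of
$\lceil n/L \rceil$ indices. By the Cauchy-Binet formula,
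$\E \det \sum_{j \in J'} x_j x_j^{\mathsf T} \ge c(n/L)^r$. These matrices have
norm at most $4n$. So for some $J'$ we have
$\sum_{j \in J'} \ell(sx_j)^2 \ge cnL^{-2}|s|^2$ for all $s$.

Let $J''$ consist of $\lceil n/L^3 \rceil$ indices with $|x_i| \le L^2$ and
$N(x_i) \ge L^{-5}$, and put $J_1 = J' \cup J''$. Let $U \subseteq J''$ have
$m-1$ elements. Then $L^{-C}|s| \le |sx^U| \le L^C|s|$. As $|x_j| \le 2\sqrt n$,
all the numbers $\ell(sx^Ux_j)$ lie in $[-1/2,1/2]$ when $|s| \le n^{-0.6}$. Thus
$$
\sum_{j \in J' \setminus U} \tn{\ell(sx^Ux_j)}^2
\ge (cnL^{-2} - mL^4) \, |sx^U|^2 .
$$
Sum over $U$, noting that each set $U \cup \{j\}$ arises at most $m$ times.
\end{proof}

For $b > 0$ put $V_J(b) = \int_{|s| \le 2b} e^{-\psi_J(s)/4} \, ds$.
Lemma~\ref{l: small} gives
\begin{equation}  \label{V1}
V_{J_1}(n^{-2/3}) \le L^C n^{-rm/2}.
\end{equation}
If $J_2$ is an anchor, the range $|s| \ge n^{-0.6}$ contributes at most
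$Ce^{-n^{0.7}/4} + CR^2e^{-n^{1.9}/4}$ to $V_{J_2}(R)$. Since $\psi_J$ increases
with $J$, we get
\begin{equation}  \label{V2}
V_{J_2}(R) \le 1, \qquad V_{J_1 \cup J_2}(R) \le L^C n^{-rm/2}.
\end{equation}

\begin{lemma}[Shifts]  \label{l: shifts}
For any real numbers $\beta_T$,
$$
\int_{|s| \le b} \exp \Big( - \sum_{T \subseteq J, \, |T|=m}
  \tn{\ell(sx^T) + \beta_T}^2 \Big) ds \le V_J(b).
$$
\end{lemma}

\begin{proof}
Let $G(s)$ be the sum in the exponent, and let $s_0$ minimize it on
$|s| \le b$. Then $\psi_J(s-s_0) \le 2G(s) + 2G(s_0) \le 4G(s)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t: sbp}}

We use Ess\'een's inequality in the following form. For a random vector $X$ in
$\A^n$ and $t > 0$,
\begin{equation}  \label{esseen}
\P(\|X\|_* \le t) \le (Ct)^{rn} \int_{\max |y_j| \le 1/t}
 \Big| \E \exp \Big( \pi \mathrm{i} \sum_j \ell(y_jX_j) \Big) \Big| \, dy.
\end{equation}
To see this, cover the ball by $C^n$ cubes of side $t$, and majorize the
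indicator of each cube by a product of shifted Fej\'er kernels.

Take $X = F(x)$ and $t = \e n^{m/2}$. Then $1/t \le n^{-2/3}$ in the first case of
the theorem, and $1/t \le R$ in the second. It is enough to bound the integral in
\eqref{esseen} by
\begin{equation}  \label{goal}
R^{r-1} (L^C n^{-rm/2})^n.
\end{equation}
Since $n^{n/L} = e^n$, we can afford to lose a fixed power of $n$ in each of
$5n/L$ coordinates. We keep only the signs of the multilinear monomials, and use
$|\cos \pi u| \le \exp(-\tn{u}^2)$.

In the independent model the integrand is at most $\prod_i e^{-\psi_J(y_i)}$, for
any $J$. So \eqref{goal} follows from \eqref{V1} and \eqref{V2}.

In the gradient model the integrand is at most $e^{-\Psi(y)}$. For $i \notin J$,
consider the terms of $\Psi$ with $S = T \cup \{i\}$ and $T \subseteq J$. They have
the form $\tn{\ell(y_ix^T) + \beta_T}^2$, where $\beta_T$ involves only the
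coordinates of $y$ in $J$. Different $i$ give different terms. By
Lemma~\ref{l: shifts}, integrating out each $y_i$ with $i \notin J$ therefore
gives a factor at most $V_J(1/t)$, and the terms with $S \subseteq J$ remain unused.
In the first case take $J = J_1$, apply \eqref{V1}, and bound the remaining
integral by $1$. This gives \eqref{goal}.

Let $x$ be generic. The region $\Psi(y) > n^{2.01}$ contributes at most
$(2R)^{2n}e^{-n^{2.01}}$, which is smaller than \eqref{goal}. The rest is covered
by at most $3n2^nR^{r-1}$ regions of the form \eqref{generic}. Fix one of them,
with anchor $J_2$. Integrate first over the coordinates outside $J_1 \cup J_2$,
using $J = J_1 \cup J_2$. Then integrate over those in $J_1 \setminus J_2$, using
$J = J_2$. The coordinates in $J_2$ range over a set of volume at most
$(2n^d)^{6n/L} \le C^n$. By \eqref{V2}, the region contributes at most
$C^n (L^Cn^{-rm/2})^{n-5n/L}$. Summing over the regions gives \eqref{goal}. \qed

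\section{Smoothness via small ball probability}  \label{s: main}

\begin{theorem}[Approximate zeros]  \label{t: main}
In both models,
$$
\P \Big( \min_{z \in \C^n, \, \|z\|_2=1} \|F(z)\|_2 \le e^{-3n\sqrt{\log n}} \Big)
\le (q_m+o(1))^n.
$$
\end{theorem}

Call a unit vector $z \in \C^n$ an {\em approximate zero} if
$\|F(z)\|_2 \le R^{-3}$. Following \cite{RV}, call it {\em compressible} if it is
within Euclidean distance $L^{-2}$ of a vector with at most $n/L^2$ nonzero
coordinates, and {\em incompressible} otherwise.

\subsection{The compressible vectors}

\begin{proposition}[Compressible zeros]  \label{p: compressible}
The probability that $\UU$ holds and $F$ has a compressible approximate zero is at
most $(q_m+o(1))^n$.
\end{proposition}

\begin{proof}
The unit vectors with at most $n/L^2$ nonzero coordinates have an $L^{-2}$-net,
made of such vectors, of cardinality $e^{o(n)}$. Every compressible vector is
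within $3L^{-2}$ of this net. So on our event, Lemma~\ref{l: lip} gives a point
$z$ of the net with $\|F(z)\|_* \le C/L$. Then $|F_i(z)| \le L^{-1/2}$ for all but
$Cn/L$ indices $i$. In both models, the values $F_i(z)$ with $i$ outside the
support of $z$ are independent copies of $g(z)$. By Lemma~\ref{l: atoms}, each is
that small with probability at most $q_m+o(1)$. There are $e^{o(n)}$ choices of $z$
and of the exceptional indices.
\end{proof}

\subsection{The incompressible vectors}

\begin{proposition}[Incompressible zeros]  \label{p: incompressible}
The probability that $\UU$ holds and $F$ has an incompressible approximate zero is
at most $R^{-1/2}$.
\end{proposition}

We first move the problem to $\A^n$. Let $\XX \subset \A^n$ consist of the points
that have at least $n/L^2$ coordinates with $N(x_i) \ge L^{-4}/2$ and are
normalized as follows. If $r=1$, then $\|x\|_* = 1$. If $r=2$, then
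$x = u+\iota v$ with $u \perp v$ and $\|u\|_* = \|v\|_* = 1$. Below, distances in
$\A^n$ are measured in the norm $\|\cdot\|_*$. Observe that
\begin{equation}  \label{near}
\text{every point within distance $n^{-1/4}$ of $\XX$ is spread.}
\end{equation}
Indeed, such a perturbation moves at most $n^{3/4}$ coordinates by more than
$n^{-1/8}$, the function $\sqrt{N}$ is $1$-Lipschitz, and at most $4n/L^4$
coordinates have norm above $L^2$.

\begin{lemma}[Reduction]  \label{l: reduction}
On the event of Proposition~\ref{p: incompressible} there is $x \in \XX$ with
\begin{equation}  \label{zero}
\|\bar F(x)\|_* \le CL/R,
\end{equation}
either for $\A = \R$, or for $\A = \A_\d$ with $R\d$ an integer.
\end{lemma}

\begin{proof}
An incompressible $z$ has at least $n/L^2$ coordinates of modulus at least
$L^{-2}n^{-1/2}$. Rotate $z$ by a phase that maximizes the norm of its real part,
and rescale. We obtain $z' = u + \mathrm{i}\d v$ with $u \perp v$,
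$\|u\|_* = \|v\|_* = 1$ and $0 \le \d \le 1$. At least $n/L^2$ coordinates satisfy
$u_j^2+\d^2v_j^2 \ge L^{-4}$, and $\|\bar F(z')\|_* \le CR^{-3}$.

If $\d \le 1/R$, take $x = u \in \R^n$ and use Lemma~\ref{l: lip}. Otherwise take
$x = u+\iota v \in \A_\d^n$. The map $\iota \mapsto \mathrm{i}\d$ is an
isomorphism from $\A_\d$ to $\C$ whose inverse has norm $1/\d$. So
$\|\bar F(x)\|_* \le CR^{-2}$. Now round $\d$ down to a multiple of $1/R$ and use
Lemma~\ref{l: lip}. In both cases $N(x_j) \ge |z_j'|^2 - Cn/R$, so $x \in \XX$.
\end{proof}

\subsection{The level sets}

Fix $\A$. For $x \in \XX$ put
$$
\Delta(x) = \min \big( \operatorname{dist}(x,\GG), \ n^{-1/3} \big).
$$
For $\e = 2^j/R \le n^{-1/3}$, $j = 0,1,\ldots$, define the level set
$$
S_\e = \{ x \in \XX :\ \e \le \Delta(x) < 2\e \}.
$$
These sets cover $\XX$ together with $S_* = \{ x \in \XX : \Delta(x) < 1/R \}$.

\begin{lemma}[A single ball]  \label{l: single}
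Let $1/R \le \e \le n^{-1/3}$, and let $x_0 \in \XX$ satisfy $\Delta(x_0) < 2\e$.
The probability that $\UU$ holds and some $x \in \XX$ within distance $\e$ of
$x_0$ satisfies \eqref{zero} is at most $R^{r-1}(L^C\e)^{rn}$.
\end{lemma}

\begin{proof}
If $\operatorname{dist}(x_0,\GG) < 2\e$, choose a generic point $x_1$ within
$2\e$ of $x_0$. Otherwise $2\e > n^{-1/3}$, and we put $x_1 = x_0$. By
\eqref{near}, $x_1$ is spread. On our event, Lemma~\ref{l: lip} gives
$\|\bar F(x_1)\|_* \le L^2\e$. In either case Theorem~\ref{t: sbp} applies to
$x_1$ with radius $L^2\e$.
\end{proof}

\begin{lemma}[Nets]  \label{l: nets}
The set $S_\e$ contains an $\e$-net of cardinality at most
$(C/\e)^{rn} \exp(-cnL^{3/4})$. The set $S_*$ contains a $(1/R)$-net of
cardinality at most $C^nR^{rn-2r+1}$.
\end{lemma}

\begin{proof}
Take a maximal $\e$-separated subset of $S_\e$. The open balls of radius $\e/2$
around its points are disjoint, avoid $\GG$, and lie in the ball $\|x\|_* \le 2$.
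Each has volume at least $(c\e)^{rn}$. The first claim follows from
Theorem~\ref{t: generic}.

For the second claim we cover all of $\XX$. The sphere $\|u\|_* = 1$ has a
$(1/R)$-net of cardinality $C^nR^{n-1}$. If $r=2$ and $u$ is within $1/R$ of a net
point $u_0$, then $v$ is within $C/R$ of the sphere in $u_0^\perp$, which has such
a net of cardinality $C^nR^{n-2}$. Refining by a constant factor and moving the
centers into $S_*$ changes only $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p: incompressible}]
For each $r$, Lemma~\ref{l: reduction} involves at most $2R^{r-1}$ algebras. Each
has at most $n^2$ level sets. By Lemmas~\ref{l: single} and \ref{l: nets}, the sets
$S_\e$ contribute a total probability of at most
$$
2n^2 R^{2r-2} L^{Cn} \exp(-cnL^{3/4}) \le 1/R.
$$
The sets $S_*$ contribute at most
$$
2R^{r-1} \cdot C^nR^{rn-2r+1} \cdot R^{r-1}(L^C/R)^{rn} \le L^{Cn}/R.
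$$
Since $L^{Cn} = R^{o(1)}$, the proposition follows.
\end{proof}

\subsection{Proofs of the main theorems}

Theorem~\ref{t: main} follows from Lemma~\ref{l: lip} and
Propositions~\ref{p: compressible} and \ref{p: incompressible}. It contains
Theorem~\ref{t: smooth} and, by \eqref{q}, the upper bounds in
Theorems~\ref{t: cubic} and \ref{t: resultant}.

For the lower bound in Theorem~\ref{t: resultant}, take a point at which $q_m$ is
attained and extend it by zeros. All $n$ forms vanish there with probability
$q_m^n$.

For the lower bound in Theorem~\ref{t: cubic}, note that the gradient of
$$
-z_1^3 - z_2^3 - z_3^3 + z_1^2z_2 + z_1^2z_3 - z_1z_2^2 - z_1z_3^2
+ z_2^2z_3 + z_2z_3^2 + z_1z_2z_3
$$
vanishes at $(1,1,1)$. With probability $2^{-10}$, this is the part of $f$ in the
first three variables. For each $i > 3$, the value of $\partial_i f$ at
$(1,1,1,0,\ldots,0)$ is a sum of six further signs, and different $i$ use different
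signs. Hence $f$ is singular with probability at least $2^{-10}(5/16)^{n-3}$. \qed

\end{document}
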